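\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\dv{\mathrm{div}\,}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newenvironment{pf}{\noindent{\it Proof:\/} }{\hfill$\diamondsuit$\medskip}
\begin{document}

\title{Counterexamples to the Bernstein problem for Abreu's equation and to Calabi's conjecture on affine maximal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By rescaling two factors along a plane curve, we construct convex hypersurfaces that answer several Bernstein problems in the negative. For every $n\ge15$, Abreu's equation has a nonquadratic convex solution on all of $\R^n$. It also has a solution on a half-space whose scalar flat Kaehler metric is complete and not Ricci flat. For every positive exponent, the affine maximal type equation has nonquadratic entire solutions in all large dimensions. Finally, for every $n\geq10$ we obtain affine complete, affine maximal hypersurfaces of $\R^{n+1}$ that are not paraboloids.
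\end{abstract}

\section{Introduction}

Let $u$ be a smooth function with positive definite Hessian on a domain $\Omega\subset\R^n$. Write $(u^{ij})$ for the inverse of $D^2u$ and $(U^{ij})$ for its cofactor matrix. Given $\theta>0$, consider the functional $\int(\det D^2u)^{1-\theta}$, replaced by $\int\log\det D^2u$ if $\theta=1$. Its critical points satisfy
\begin{equation}\label{main}
U^{ij}w_{ij}=0,\qquad w=(\det D^2u)^{-\theta},
\end{equation}
and we call them {\em $\theta$-maximal}. For $\theta=\frac{n+1}{n+2}$ the functional is the affine area, and the graph of $u$ is an {\em affine maximal} hypersurface. For $\theta=1$ we get {\em Abreu's equation} $(u^{ij})_{ij}=0$, which describes scalar flat toric Kaehler metrics [A].

The Bernstein problem asks whether a global solution of (\ref{main}) must be a quadratic polynomial. Three meanings of ``global'' are classical. One may ask that $u$ be {\em entire} ($\Omega=\R^n$), or more generally that its graph be Euclidean complete. One may ask that the {\em Hessian metric} $D^2u$ be complete. Or one may ask that the {\em affine metric} $(\det D^2u)^{-1/(n+2)}D^2u$ be complete. For affine maximal surfaces the first question is due to Chern [Ch] and the third to Calabi [C2]. Both conjectures have since been studied in arbitrary dimension (see [LXSJ]).

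The positive answers came first. In 2000 Trudinger and Wang [TW1] proved Chern's conjecture for $n=2$, and found the singular solution $\sqrt{|x|^9+t^2}$ on $\R^9\times\R$. Calabi's conjecture for $n=2$ was proved in 2001 and 2002 in [LJ1] and [TW2]; the latter paper shows that affine completeness implies Euclidean completeness for all $n\ge2$. In 2003 Li and Jia [LJ2] treated affine maximal graphs with complete Hessian metric for $n=2,3$. Entire solutions of Abreu's equation in the plane are quadratic by [LJ3] and [Z]. Jia and Li [JL] showed that a complete Hessian metric with vanishing Kaehler scalar curvature is flat if $n\le5$.

In the other direction, Du [D] and then Sun and Xu [SX] found nonquadratic Euclidean complete solutions for exponents $\theta\le\frac n{n+1}$. In October 2026 a smooth nonquadratic entire affine maximal graph was obtained for $n=10$ in [O], with no assertion about the completeness of its affine metric. To our knowledge, no counterexample was known for any $\theta>\frac{n+1}{n+2}$, and in particular none for Abreu's equation in any dimension.

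Our purpose is to give counterexamples under each of the three hypotheses.
\begin{itemize}
\item Equation (\ref{main}) has a nonquadratic entire solution if $0<\theta\le1$ and $n\ge15$, and also if $\theta>1$ and $n\ge100\,\theta^2$ (Corollary 2). So {\em the Bernstein theorem for Abreu's equation fails for all $n\ge15$.}
\item For $n\ge15$, Abreu's equation has a nonquadratic solution with complete Hessian metric. It yields a complete scalar flat Kaehler metric, with a free action of the $n$-torus, that is not Ricci flat (Corollaries 3 and 4).
\item {\em Calabi's conjecture fails for all $n\ge10$}, and for $n\ge17$ the counterexamples depend on an arbitrary convex cone in $\R^3$ (Corollaries 5 and 6).
\end{itemize}

The method comes from the work of Castro, Li and Urbano [CLU] on Hamiltonian-minimal Lagrangian submanifolds. They combine two Legendrian immersions and a curve into the product $(\gamma_1\psi_1,\gamma_2\psi_2)$. Its Legendrian angle is the sum of a term coming from the curve and terms coming from the factors. Harmonicity of the angle then becomes an ordinary differential equation, even when the angle is not constant. Here $\log\det D^2u$ plays the part of the angle. For Abreu's equation we use a sphere and a second factor along which this angle is linear. For Calabi's conjecture the second factor is a hyperbolic affine sphere. In affine geometry such products go back to Calabi's composition of affine spheres [C1], and the singular solution of [TW1] is one of them.

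For $n=10$ the hypersurface of Corollary 6 has the rotational and hyperbolic symmetries of that singular solution, and it may well coincide with the example of [O]. In that dimension we claim only its affine completeness as new. We do not decide the entire problem for Abreu's equation when $3\le n\le14$, and we do not produce a solution that is both entire and complete for the Hessian metric.

\section{Convex graphs versus Lagrangian submanifolds}

Endow $\R^n\times\R^n$ with the symplectic form $\sum dx_i\wedge d\xi_i$ and the neutral metric $\sum dx_i\,d\xi_i$. The graph of $Du$ is a spacelike Lagrangian submanifold with induced metric $D^2u$. Up to a constant factor, its Lagrangian angle is
\[
\beta=\log\det D^2u .
\]
We call $\beta$ the {\em angle} of $u$, and denote by $\eta=u^{ij}\beta_j\partial_i$ its gradient in the Hessian metric. The symbol div always means the Euclidean divergence.

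\begin{lemma}
The function $u$ is $\theta$-maximal if and only if
\begin{equation}\label{div}
\dv\eta+(1-\theta)\,\eta(\beta)=0 .
\end{equation}
\end{lemma}
\begin{pf}
The rows of $U^{ij}=e^\beta u^{ij}$ are divergence free and $w=e^{-\theta\beta}$. Hence $U^{ij}w_{ij}=-\theta\,\dv(e^{(1-\theta)\beta}\eta)$.
\end{pf}

For $\theta=1/2$, equation (\ref{div}) says that $\beta$ is harmonic for the Hessian metric, which is the analogue of Hamiltonian minimality. Note also that if $u$ is $\theta$-maximal, then so is $u(x)+|z|^2/2$ on $\Omega\times\R^l$, with the same $\theta$.

We recall the geometric meaning of the case $\theta=1$. Let $T^n$ be the torus with angular coordinates $t_i$.

\begin{proposition}
The metric $G_u=u_{ij}dx_idx_j+u^{ij}dt_idt_j$ on $\Omega\times T^n$ is Kaehler. It is scalar flat if and only if $u$ solves Abreu's equation, and Ricci flat if and only if $\beta$ is an affine function of $Du$. It is complete if $D^2u$ is complete.
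\end{proposition}
\begin{pf}
The Kaehler property and the formula for the scalar curvature are in [A]. The functions $u_j+it_j$ are local holomorphic coordinates, and the Ricci form is a constant multiple of $i\partial\bar\partial\beta$. The projection onto $(\Omega,D^2u)$ is a proper Riemannian submersion.
\end{pf}

Our examples are rotationally symmetric in some of the variables. The next lemma gives their regularity on the axis.

\begin{lemma}
Consider an analytic system $\dot a=aA(a,v)$, $\dot v=B(a,v)$ near $(0,v_0)\in\R\times\R^l$. Suppose that $A(0,v_0)>0$, $B(0,v_0)=0$, and the eigenvalues of $\partial_vB(0,v_0)$ are negative. Then an orbit with $a>0$ issues from $(0,v_0)$, and along it $v$ is an analytic function of $a$ up to $a=0$.

If $s$ is a parameter on this orbit such that $da/ds=2a+O(a^2)$ is analytic in $a$, then $a$ is an analytic function of $e^{2s}$, vanishing at $0$ with positive derivative.
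\end{lemma}
\begin{pf}
The unstable manifold is an analytic curve transverse to $\{a=0\}$. Integrating $2\,ds=da/a+(\mbox{analytic})\,da$ gives $e^{2s}=a\,f(a)$ with $f$ analytic and positive. This relation can be inverted near $a=0$.
\end{pf}

We call this orbit the {\em regular orbit}.

\section{A construction of $\theta$-maximal graphs from a curve}

In this section and the next two, $n=p+1$ with $p\ge2$, $x\in\R^p$ and $r=|x|$. We write $g_S$ for the metric of the unit sphere $\Sp^{p-1}$. Fix $k>1$ and put $\kappa=nk-2p$. Given a plane curve $\gamma(s)=(e^s,e^{\varphi(s)})$, consider the hypersurface
\[
(s,\omega,y)\longmapsto\big(\gamma_1(s)\,e^y\omega,\ y,\ \gamma_2(s)\,e^{ky}\big),\qquad \omega\in\Sp^{p-1},\ y\in\R .
\]
It is the graph of
\begin{equation}\label{ans1}
u(x,y)=e^{ky+\varphi(s)},\qquad s=\log r-y .
\end{equation}
Primes denote derivatives with respect to $s$.

\begin{theorem}
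Suppose that $a=\varphi'$ takes values in $(0,k)$, and define $b$ by
\begin{equation}\label{defb}
(k^2-a)\,a'=a(k-a)^2(1+b).
\end{equation}
If $b>0$, then the function (\ref{ans1}) has positive definite Hessian, and its angle is
\begin{equation}\label{angle1}
\beta=\kappa y+\Lambda(s),\qquad \Lambda=n\varphi-2ps+p\log a+2\log(k-a)+\log b .
\end{equation}
\end{theorem}
\begin{pf}
We have $ru_r=au$ and $u_y=(k-a)u$. Differentiating again gives $D^2u=u\,(H+a\,g_S)$, where, in the frame $(r\partial_r,\partial_y)$,
\[
H=\begin{pmatrix}a^2-a+a'&a(k-a)-a'\\ a(k-a)-a'&(k-a)^2+a'\end{pmatrix}.
\]
By (\ref{defb}),
\[
\det H=(k^2-a)a'-a(k-a)^2=a(k-a)^2b .
\]
If $b>0$, then $a'>0$, so $H_{22}>0$ and $H$ is positive definite. Finally $\det D^2u=u^nr^{-2p}a^{p-1}\det H$, and $\log r=s+y$.
\end{pf}

Since the angle splits as a sum, equation (\ref{div}) becomes a condition on the curve alone. We introduce a parameter $\sigma$ by
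\[
\frac{ds}{d\sigma}=\frac{k^2-a}{k-a},
\]
and denote $d/d\sigma$ by a dot. Put $c=(p-k)\kappa+(1-\theta)\kappa^2$.

\begin{corollary}
Let $(a,b,M)$, with $0<a<k$ and $b>0$, be a solution of
\begin{equation}\label{sys1}
\begin{aligned}
\dot a&=a(k-a)(1+b),\\
\dot b&=b\,\big[\,pk+a-b\,(pk-(p+2)a+aM)\,\big],\\
\dot M&=c-(pk+ab)M+(1-\theta)\,abM^2 .
\end{aligned}
\end{equation}
If $\varphi'=a$, then the function (\ref{ans1}) is $\theta$-maximal.
\end{corollary}
\begin{pf}
The first equation is (\ref{defb}). Differentiating $\Lambda$ gives
\[
(k^2-a)\Lambda'=(na-2p)(k^2-a)+(k-a)\Big[(pk-(p+2)a)(1+b)+\frac{\dot b}{b}\Big].
\]
We insert the second equation and use the identity
\[
(na-2p)(k^2-a)+(k-a)(2pk-na)=a(k-1)\kappa .
\]
The result is
\begin{equation}\label{Lp}
(k^2-a)\Lambda'=a\,\big[(k-1)\kappa-(k-a)bM\big].
\end{equation}

Write $\eta=u^{-1}(P\,r\partial_r+Q\,\partial_y)$, so that $H(P,Q)^t=(\Lambda',\kappa-\Lambda')^t$. We claim that
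\[
P=\frac{\kappa-kM}{k^2-a},\qquad Q=\frac1{k^2-a}\Big(\kappa+\frac{(k-1)aM}{k-a}\Big).
\]
For these values $P-Q=-M/(k-a)$. The sum of the two linear equations is $(k-1)aP+k(k-a)Q=\kappa$, which holds. The first of them is $(k-1)aQ+H_{11}(P-Q)=\Lambda'$. It follows from (\ref{Lp}), because (\ref{defb}) gives
\[
(k^2-a)H_{11}=a\,[\,a(k-1)^2+(k-a)^2b\,].
\]
This proves the claim.

Now
\[
u\,\dv\eta=(P-Q)'+(p-a)P-(k-a)Q,\qquad u\,\eta(\beta)=\kappa Q+(P-Q)\Lambda' .
\]
Since $(k^2-a)(P-Q)'=-\dot M-a(1+b)M$, we obtain
\begin{align*}
(k^2-a)\,u\,\dv\eta&=-\dot M+(p-k)\kappa-(pk+ab)M,\\
(k^2-a)\,u\,\eta(\beta)&=\kappa^2+abM^2 .
\end{align*}
So (\ref{div}) is the third equation of (\ref{sys1}).
\end{pf}

System (\ref{sys1}) has the equilibrium $(0,1,c/(pk))$. The linearization there is triangular, with eigenvalues $2k,-pk,-pk$. Hence Lemma 2 provides a regular orbit. We write $t^+=\max\{t,0\}$.

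\begin{lemma}
Let $\theta>0$. Suppose that for some $b_*>1$ and $M_*=2+n/b_*$ we have
\begin{equation}\label{crit1}
c>k(p+b_*)M_*+(\theta-1)^+\,k\,b_*M_*^2 .
\end{equation}
Then the regular orbit of (\ref{sys1}) exists for all $\sigma\in\R$, and it satisfies $0<a<k$, $0<b<b_*$ and $M>M_*$.
\end{lemma}
\begin{pf}
The planes $a=0$, $a=k$ and $b=0$ are invariant, so $0<a<k$ and $b>0$. By (\ref{crit1}) we have $c/(pk)>M_*$. Thus $b<b_*$ and $M>M_*$ for $\sigma$ near $-\infty$.

Consider a first time at which one of these two inequalities fails. If $b=b_*$ at that time, then $M\ge M_*$ gives
\[
\dot b/b\le pk+a-b_*\big(pk-(p+2)a+aM_*\big)=p\,(b_*-1)(a-k)<0 .
\]
If $M=M_*$, then $0<ab<kb_*$ and (\ref{crit1}) give $\dot M>0$. Both cases are impossible.

It remains to exclude the blow-up of $M$. The positive function $R=bM$ satisfies
\[
\dot R=bc+R\,[\,a-b(pk-na)\,]-\theta aR^2\le C(1+R)
\]
for a constant $C$. So $R$ does not blow up in finite time. Neither does $M$, because $\dot M\le c+|1-\theta|\,kRM$.
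\end{pf}

\section{Entire $\theta$-maximal graphs}

We now choose the parameters in Lemma 3.

\begin{corollary}
Suppose that $0<\theta\le1$ and $n\ge15$, or that $\theta>1$ and $n\ge100\,\theta^2$. Then there is a real analytic function on $\R^n$, with positive definite Hessian everywhere, that solves (\ref{main}) and is not a quadratic polynomial. In particular this holds for Abreu's equation for all $n\ge15$.
\end{corollary}
\begin{pf}
Assume first that (\ref{crit1}) holds, and take the regular orbit. Since $ds/d\sigma\ge k$, the parameter $s$ runs over all of $\R$. By (\ref{defb}) and Lemma 2, near $s=-\infty$ the function $a$ is analytic in $e^{2s}=r^2e^{-2y}$. The same is then true of $\varphi=\int_{-\infty}^sa$. Therefore (\ref{ans1}) extends analytically to $\R^p\times\R$, and near the axis
\[
u=e^{ky}+C\,r^2e^{(k-2)y}+O(r^4),\qquad C>0 .
\]
The Hessian is positive definite on the axis by this expansion, and elsewhere by Theorem 1. Equation (\ref{main}) holds off the axis by Corollary 1, and on it by continuity. Since $u(0,y)=e^{ky}$, the solution is not quadratic.

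For $0<\theta\le1$ take
\[
p=14,\qquad k=5,\qquad b_*=10,\qquad M_*=7/2 .
\]
Then $\kappa=47$ and $c\ge9\cdot47=423$, while the right side of (\ref{crit1}) is $5\cdot24\cdot\frac72=420$. This settles $n=15$. For larger $n$ we add squares of new variables.

For $\theta>1$ and $n\ge100\,\theta^2$ take $b_*=n$ and $M_*=3$, and choose $k$ so that $\kappa=p/(2\theta)$. Then $1<k<5/2$, and
\[
c=\kappa\,\big(p-k-(\theta-1)\kappa\big)>\frac{p(p-5)}{4\theta}>\frac{n(n-7)}{4\theta}\ge\frac{45}2\,\theta n .
\]
The right side of (\ref{crit1}) is $3k(p+n)+9(\theta-1)kn$, which is at most $9\theta kn<\frac{45}2\theta n$.
\end{pf}

\begin{remark}
{\rm The Hessian metrics of these solutions are incomplete, because the half-axis $\{x=0,\ y<0\}$ has finite length. The cause is that the symmetries $(x,y)\mapsto(e^tx,y+t)$ act by homotheties. In the next section we use symmetries that act by isometries.}
\end{remark}

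\section{Complete scalar flat Kaehler metrics}

Put $\alpha=1/p$. On the half-space $\{(x,\tau)\in\R^p\times\R:\tau>0\}$ consider
\begin{equation}\label{ans2}
u(x,\tau)=\varphi(s)-\log\tau,\qquad s=\log r-\alpha\log\tau .
\end{equation}
The maps $(x,\tau)\mapsto(\lambda^\alpha x,\lambda\tau)$, $\lambda>0$, change $u$ by a constant, so they preserve $D^2u$. For $a=\varphi'>0$ we set
\[
E=1+\alpha a,\qquad F=E-\alpha^2a,\qquad \zeta=\frac{\alpha a}{E}\in(0,1).
\]
Then $F/E=1-\alpha\zeta$. In this section a dot denotes $d/d\sigma$, where $ds/d\sigma=1-\alpha\zeta$.

\begin{theorem}
Let $Z_0=8(2\theta-1)$, and let $(\zeta,b,Z)$, with $0<\zeta<1$ and $b>0$, be a solution of
\begin{equation}\label{sys2}
\begin{aligned}
\dot\zeta&=\zeta(1-\zeta)(1+b),\\
\dot b&=b\,\big[(p+\zeta)(1-b)+\zeta bZ\big],\\
\dot Z&=p\,(Z_0-Z)+\zeta bZ\,\big(1-(1-\theta)Z\big).
\end{aligned}
\end{equation}
If $\varphi'=a=p\zeta/(1-\zeta)$, then the function (\ref{ans2}) has positive definite Hessian and is $\theta$-maximal. Moreover $D^2u\ge ab\,ds^2$, and the angle is
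\[
\beta=-4\log\tau+\Lambda(s),\qquad\Lambda=-2ps+p\log a+\log E+\log b .
\]
\end{theorem}
\begin{pf}
The first equation says $\dot a=a(1+b)$, that is, $Fa'=aE(1+b)$. From $ru_r=a$ and $\tau u_\tau=-E$ we get $D^2u=H+a\,g_S$, where, in the frame $(r\partial_r,\tau\partial_\tau)$,
\[
H=\begin{pmatrix}a'-a&-\alpha a'\\-\alpha a'&\alpha^2a'+E\end{pmatrix},\qquad\det H=Fa'-aE=aEb .
\]
So $H$ is positive definite. The formula for $\beta$ follows from $\det D^2u=a^pEb\,r^{-2p}\tau^{-2}$.

The vector $(\alpha,1)$ spans the kernel of $ds$ in this frame. It satisfies $H(\alpha,1)^t=(-\alpha a,E)^t$, and its squared length is $F$. Hence
\[
D^2u\ge\frac{\det H}{F}\,ds^2\ge ab\,ds^2 .
\]

By the second equation,
\[
\dot\Lambda=-2p+2\zeta+(p+\zeta)(1+b)+\dot b/b=\zeta(bZ+4),
\]
so $F\Lambda'=\alpha a(bZ+4)$. Write $\eta=(V+\alpha Q)\,r\partial_r+Q\,\tau\partial_\tau$. The linear system that defines $\eta$ is equivalent to
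\[
(a'-a)V-\alpha aQ=\Lambda',\qquad -\alpha aV+FQ=-4 .
\]
Since $F(a'-a)=a(Eb+\alpha^2a)$, its solution is
\[
V=\frac{\alpha Z}{E},\qquad Q=\frac{\alpha\zeta Z-4}{F}.
\]
Now $\dv\eta=V'+pV+2Q$ and $\eta(\beta)=V\Lambda'-4Q$. Using $\dot E/E=\zeta(1+b)$, we find
\[
F\,\dv\eta=\alpha\,\big[\dot Z+pZ-\zeta bZ-8p\big],\qquad F\,\eta(\beta)=\alpha\,\big[\zeta bZ^2+16p\big].
\]
Thus (\ref{div}) is the third equation of (\ref{sys2}).
\end{pf}

The equilibrium $(0,1,Z_0)$ has eigenvalues $2,-p,-p$, so there is again a regular orbit.

\begin{lemma}
Let $1/2<\theta\le1$. Suppose that $Z_0<Z_*<n$, put $b_*=n/(n-Z_*)$, and assume that
\begin{equation}\label{crit2}
p\,(Z_*-Z_0)\ge b_*Z_*\,\big(1-(1-\theta)Z_*\big)^+ .
\end{equation}
Then the regular orbit of (\ref{sys2}) exists for all $\sigma\in\R$, and it satisfies $0<\zeta<1$, $1<b<b_*$ and $0<Z<Z_*$.
\end{lemma}
\begin{pf}
The inequalities $0<\zeta<1$ and $b>0$ are preserved. Near $\sigma=-\infty$ we have $b<b_*$ and $0<Z<Z_*$. Consider a first time at which one of these fails.

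If $Z=0$, then $\dot Z=pZ_0>0$. If $Z=Z_*$, then $\dot Z<0$, by (\ref{crit2}), $Z_0<Z_*$ and $\zeta b<b_*$. If $b=b_*$, then $b_*Z_*=n(b_*-1)$ gives
\[
\dot b/b\le p\,(b_*-1)(\zeta-1)<0 .
\]
Each case is impossible, so the orbit is bounded and exists for all time.

Finally, $\dot b>0$ whenever $b\le1$. As $b\to1$ when $\sigma\to-\infty$, this forces $b>1$.
\end{pf}

\begin{corollary}
Suppose that $1/2<\theta\le1$ and $n\ge15$, or that $\theta=\frac{n+1}{n+2}$ and $n\ge10$. Then there is a nonquadratic $\theta$-maximal function on a half-space of $\R^n$ whose graph is Euclidean complete and whose Hessian metric is complete.
\end{corollary}
\begin{pf}
In the first case it suffices to treat $n=15$ and then add squares. Take $Z_*=11$, so that $b_*=15/4$. The left side of (\ref{crit2}) is at least $42$, and the right side is at most $165/4$.

In the second case $Z_0=8n/(n+2)$, and we take $Z_*=60/7$. Then (\ref{crit2}) reads
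\[
(n-1)(n+30)\ge15n\,\frac{7n-46}{7n-60}.
\]
For $n\ge10$ the right side is at most $36n$, and $(n-1)(n+30)-36n=(n-10)(n+3)\ge0$.

Take the regular orbit. Since $ds/d\sigma>1-\alpha$, the parameter $s$ runs over all of $\R$. By Lemma 2, applied to $\zeta$, the function $\varphi=\int_{-\infty}^sa$ is analytic in $e^{2s}$ near $s=-\infty$. So $u$ is analytic on the half-space, and near the axis
\begin{equation}\label{axis2}
u=-\log\tau+C\,r^2\tau^{-2\alpha}+O(r^4),\qquad C>0 .
\end{equation}
By this expansion and Theorem 2, $u$ has positive definite Hessian and is $\theta$-maximal everywhere. Since $u\ge-\log\tau$, its graph is closed in $\R^{n+1}$, and therefore Euclidean complete.

The function $a$ is increasing and $b>1$. Hence $D^2u\ge a(0)\,ds^2$ on $\{s\ge0\}$, and every curve of finite length stays in a set $K=\{r\le C_1\tau^\alpha\}$. This set is compact modulo the isometries $(x,\tau)\mapsto(\lambda^\alpha x,\lambda\tau)$. So there is $\delta>0$ such that the closed $\delta$-ball about each point of $K$ is compact. It follows that every curve of finite length converges, which proves completeness.
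\end{pf}

\begin{corollary}
For every $n\ge15$, the manifold $\R^{n-1}\times(0,\infty)\times T^n$ carries a complete scalar flat Kaehler metric that is invariant under $T^n$ and is not Ricci flat.
\end{corollary}
\begin{pf}
Apply Proposition 1 to the solution of Corollary 3 with $\theta=1$. On the axis, (\ref{axis2}) gives $Du=(0,-1/\tau)$ and $\beta=-4\log\tau+\mbox{constant}$. Thus $\beta$ is not an affine function of $Du$.
\end{pf}

In particular, the theorems of [JL] and [LJ2] quoted in the introduction do not extend to $n\ge15$ and $n\ge10$, respectively.

\section{The affine complete case}

We use two known facts from affine differential geometry (see [LSZH]).

First, let $g$ be the affine metric, $\mathcal U$ the affine conormal and $\mathcal H$ the affine mean curvature of a locally strongly convex hypersurface of $\R^{n+1}$. Then $\Delta_g\,\mathcal U=-n\mathcal H\,\mathcal U$. So the hypersurface is affine maximal ($\mathcal H=0$) as soon as one nowhere vanishing component of $\mathcal U$ is harmonic.

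Second, let $\mathcal C\subset\R^{q+1}$, $q\ge1$, be an open convex cone whose closure contains no line. By the theorem of Cheng and Yau [CY1], [CY2], there is a properly embedded hyperbolic affine sphere $\psi:N^q\to\mathcal C$ that is asymptotic to $\partial\mathcal C$, has affine normal $\psi$, and has complete affine metric $g_N$. Its conormal $\nu$ satisfies $\Delta_N\nu=q\nu$, and $\langle\nu,e\rangle>0$ for every $e\in\mathcal C$. For $q=1$ it is a branch of a hyperbola.

From now on $n=p+q$, with $p\ge2$, and $m=q+1$.

\begin{theorem}
Let $h>0$ be a smooth function on $\R^p$ with positive definite Hessian, and put $\Phi=(h^{-q}\det D^2h)^{1/(n+2)}$. Then
\[
\Psi:\R^p\times N\longrightarrow\R^{n+1},\qquad\Psi(x,z)=\big(x,\,h(x)\psi(z)\big),
\]
is a locally strongly convex embedding with affine metric
\begin{equation}\label{affm}
g=\Phi^{-1}\big(D^2h+h\,g_N\big).
\end{equation}
It is affine maximal if and only if
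\begin{equation}\label{red}
\dv\big(h^q\,(D^2h)^{-1}D\Phi\big)=q\,h^{q-1}\Phi .
\end{equation}
\end{theorem}
\begin{pf}
Use the transversal field $(0,\psi)$. Its conormal is $(-Dh,\nu)$, its second fundamental form is $D^2h+h\,g_N$, and it induces the volume form $h^q\,dx\,dv_N$. The determinant of the second fundamental form with respect to this volume form is $\Phi^{n+2}$. This gives (\ref{affm}), together with
\[
\mathcal U=\Phi^{-1}(-Dh,\nu),\qquad dv_g=\Phi h^q\,dx\,dv_N .
\]
For $e\in\mathcal C$ and $f=\langle\nu,e\rangle$, the function $\Phi^{-1}f$ is a positive component of $\mathcal U$. Since $\Delta_Nf=qf$,
\[
\Phi h^q\,\Delta_g(\Phi^{-1}f)=f\,\big[-\dv\big(h^q(D^2h)^{-1}D\Phi\big)+q\,h^{q-1}\Phi\big],
\]
and the result follows.
\end{pf}

Let $h$ be radial, and let a dot now denote $r\,d/dr$. Put $a=rh_r/h$, $b=rh_{rr}/h_r$ and $S=p+ma$. Consider the system
\begin{equation}\label{sys3}
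\dot a=a(1+b-a),\qquad \dot b=b\,\Big[\,p(1-b)+qa+\frac{(n+2)\,a\,(mb-1)}{S}\,\Big].
\end{equation}
Its first equation is an identity, and its second is a third order equation for $h$. The equilibrium $(0,1)$ has eigenvalues $2$ and $-p$.

\begin{lemma}
\begin{enumerate}
\item Every solution of (\ref{sys3}) with $a,b>0$ gives a radial solution of (\ref{red}).
\item Suppose that
\begin{equation}\label{crit3}
p>q+1,\qquad(p-q)^2\ge4(p-1)(q+1).
\end{equation}
Then the regular orbit of (\ref{sys3}) exists for all $r>0$, is bounded, and satisfies $a>0$ and $b>1$.
\end{enumerate}
\end{lemma}
\begin{pf}
Put $X=(m-1/b)/S$. From $\Phi^{n+2}=h^{-q}(h_r/r)^p\,b$ and (\ref{sys3}) we get $\dot\Phi=abX\Phi$. Hence $r^{p-1}h^q\Phi_r/h_{rr}=r^ph^{q-1}\Phi X$, and (\ref{red}) becomes
\[
\dot X+X\big(p+(q-1)a+abX\big)=q .
\]
To verify this, differentiate $SX=m-1/b$:
\[
S\dot X=\frac{p+qa}{b}-p+aX\big[n+2-m(1+b-a)\big].
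\]
Add $S\,abX^2=aX(mb-1)$ and use $n+1-m=p$. This gives
\[
S(\dot X+abX^2)=\frac{p+qa}b-p+aSX .
\]
Therefore
\[
S\big[\dot X+X(p+(q-1)a+abX)\big]=\frac{p+qa}b-p+SX(p+qa)=m(p+qa)-p=qS ,
\]
which proves part 1.

For part 2, write the second equation as $S\,\dot b/b=A(a)-bB(a)$, where
\[
A=p^2+(2pq-q-2)\,a+qm\,a^2,\qquad B=p^2-(q+2)m\,a .
\]
For $a\ge0$ the function $A$ is increasing and $B$ is decreasing. Moreover
\[
A-(a-1)B=2m^2a^2-\big((p-q)^2+4m\big)a+2p^2 .
\]
By (\ref{crit3}) this polynomial has positive real roots. Their product is $p^2/m^2>1$, so the larger root $a_*$ exceeds $1$. Put $b_*=a_*-1$. Then $A(a_*)=b_*B(a_*)$, and $A(a_*)>p^2>B(a_*)$ shows that $b_*>1$.

The regular orbit thus starts in the rectangle $0<a<a_*$, $0<b<b_*$. The axes are invariant. On the side $a=a_*$, $b<b_*$ we have $\dot a<0$. On the side $b=b_*$, $a<a_*$ we have $\dot b<0$. The corner $(a_*,b_*)$ is an equilibrium. So the orbit never leaves the rectangle.

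Finally $A>\max\{B,0\}$ for $a>0$, so $\dot b>0$ whenever $b\le1$. As in Lemma 4, this gives $b>1$.
\end{pf}

\begin{corollary}
Let $p$ and $q$ satisfy (\ref{crit3}), and let $\mathcal C\subset\R^{q+1}$ be an open convex cone whose closure contains no line. Then there is an affine complete, affine maximal hypersurface of $\R^{p+q+1}$ that is an entire graph and bounds a convex set with recession cone $\{0\}\times\overline{\mathcal C}$.
\end{corollary}
\begin{pf}
Take the regular orbit and $h=\exp\int_0^ra\,dr/r$. By Lemma 2, $h$ is analytic on $\R^p$, and $D^2h(0)$ is positive definite. Elsewhere $D^2h$ is positive definite because $a,b>0$. By Lemma 5 and Theorem 3, $\Psi$ is affine maximal.

For $e\in\mathcal C$, each dilate of $\psi(N)$ is an entire graph in the direction $e$. So the image of $\Psi$ is an entire convex graph in the direction $(0,e)$. It bounds the set of points $(x,\lambda\psi(z))$ with $\lambda\ge h(x)$. Since $b>1$, the function $h$ grows at least quadratically. Hence the recession cone of this set is $\{0\}\times\overline{\mathcal C}$.

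It remains to prove that (\ref{affm}) is complete. We have
\[
g\ge\frac{abh}{\Phi}\,\frac{dr^2}{r^2},\qquad\Big(\frac h\Phi\Big)^{n+2}=\frac{h^{2m}r^{2p}}{a^p\,b}.
\]
The functions $a$ and $b$ are bounded, and $h\ge1$. So $h/\Phi$ has a positive lower bound for $r\ge1$. So does $ab$, because $b>1$ and $\dot a\ge a(2-a)$. Thus $r$ is bounded along every curve of finite length. Where $r$ is bounded, $g$ dominates a positive multiple of the complete metric $|dx|^2+g_N$. Hence every such curve converges.
\end{pf}

\begin{corollary}
For every $n\ge10$ there is a locally strongly convex, affine maximal hypersurface of $\R^{n+1}$ that is both affine complete and Euclidean complete, and is not an elliptic paraboloid. For $n\ge17$, every linear equivalence class of open convex cones in $\R^3$ whose closures contain no line gives such a hypersurface, and different classes give affinely inequivalent ones.
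\end{corollary}
\begin{pf}
Condition (\ref{crit3}) holds for $q=1$, $p\ge9$ and for $q=2$, $p\ge15$. The recession cone is an affine invariant up to linear equivalence, and that of an elliptic paraboloid is a ray.
\end{pf}

\end{document}
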